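\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,chngcntr}
\usepackage{hyperref}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}{Notation}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

\begin{document}
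\title[Direct images at normal crossings]{On the effective freeness of direct images at normal crossings of the discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{direct images of canonical bundles, Fujita's conjecture, effective results.}
\subjclass[2020]{Primary 14C20; Secondary 14D07, 14F18}

\begin{abstract}
Let $f:Y\to X$ be a surjective morphism of smooth projective varieties, smooth outside a divisor $B$, and let $L$ be ample on $X$. When $B$ has simple normal crossings, Kawamata proved that $f_*\omega_Y\otimes L^{\otimes l}$ is globally generated for $l$ quadratic in $n=\dim X$. We study the case where $B$ has normal crossings but may cross itself. A bound depending only on $n$ still exists, but it grows at least exponentially. In particular the conjecture of Popa and Schnell fails in this situation. We bound the twist in terms of a combinatorial invariant of the local monodromy, and show that this bound is asymptotically sharp.
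\end{abstract}
\maketitle

\subsection{Introduction}

The aim of this paper is to find out how much positivity is needed to generate the direct image of a canonical bundle at the mildest singular points of the discriminant. We work over the complex numbers. The question comes from the following relative form of Fujita's conjecture \cite[Conjecture 1.3]{PS}.

\begin{conjecture}[Popa--Schnell]\label{conj}
If $f:Y\to X$ is a morphism of smooth projective varieties, $\dim X=n$, and $L$ is an ample line bundle on $X$, then $f_*\omega_Y^{\otimes k}\otimes L^{\otimes l}$ is globally generated whenever $k\ge1$ and $l\ge k(n+1)$.
\end{conjecture}

Popa and Schnell proved this when $L$ is also globally generated. For arbitrary $L$ and $k=1$, the basic result is due to Kawamata \cite[Theorem 1.7]{Kaw}: if $f$ is surjective and smooth outside a \emph{simple} normal crossing divisor, then $f_*\omega_Y\otimes L^{\otimes l}$ is globally generated for $l>\binom{n+1}{2}$, and for $l>n$ if $n\le4$. Dutta \cite{Dut} observed that generation at a point $x$ only requires this hypothesis in a Zariski neighbourhood of $x$, and used the local statement to prove generic generation for every $k$.

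\step{Other work.} The generic bounds were improved by Deng \cite{Den}, and extended to log canonical pairs by Dutta and Murayama \cite{DM}. Iwai \cite{Iwa} proved generation at all regular values for $l\ge k(n+1)+\binom n2$. For $f=\mathrm{id}$ and $k=1$, Han \cite{Han} obtained a linear bound, and a proof of Fujita's freeness conjecture appeared in \cite{OAI}.

\smallskip
Suppose now that the discriminant has normal crossings, but that its components are allowed to cross themselves. The sheaf $f_*\omega_Y$ is still locally free, and analytically over any point this situation cannot be distinguished from Kawamata's. We will see that the answer is nevertheless very different. It is governed by the following invariant.

\begin{notation}\label{not}
Let $f$ be smooth, over a neighbourhood of $x$, outside the divisor $z_1\cdots z_s=0$, where the $z_i$ are analytic coordinates. Then $f_*\omega_Y$ has a local frame adapted to the monodromy, each member of which has Hodge norm $\prod|z_i|^{-\beta_i}$ up to logarithmic factors, for some $\beta\in[0,1)^s$ (see Lemma \ref{local}). We call these vectors $\beta$ the \emph{weights} of $f$ at $x$, and order them coordinatewise. The \emph{width} $\rho(f,x)$ is the largest number of pairwise incomparable weights.
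\end{notation}

\begin{introthm}\label{A}
Let $2\le p\le n-1$ and $l\le\binom{n-1}{p}-p$ be integers. There are a generically finite surjective morphism $f:Y\to X$ of smooth projective $n$-folds, smooth outside a normal crossing divisor, an ample line bundle $L$ on $X$, and a point $x\in X$ with $\rho(f,x)=\binom np$, such that
\[f_*\omega_Y\otimes L^{\otimes l}\]
is not generated by global sections at $x$.
\end{introthm}

Taking $p=2$, we see that Conjecture \ref{conj} fails for normal crossing discriminants in every dimension $n\ge6$. Taking $p=4$, Kawamata's quadratic bound fails for $n\ge9$. Taking $p=\lfloor n/2\rfloor$, every polynomial bound fails. There are similar examples with connected fibres (Proposition \ref{fibre}).

In the other direction, there is a bound which does not depend on the rank of $f_*\omega_Y$ or on the order of the monodromy.

\begin{introthm}\label{B}
Let $f:Y\to X$ be a surjective morphism of smooth projective varieties, with $\dim X=n$. Assume that, over a Zariski neighbourhood of $x\in X$, $f$ is smooth outside a normal crossing divisor. Put $r=\min\{\rho(f,x),n!\}$. Let $A$ be an ample line bundle such that
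\[A^d\cdot V\ge\big(r+3n^2\sqrt r\big)^d\]
for every irreducible closed subvariety $V\ni x$ of dimension $d\ge1$. Then $f_*\omega_Y\otimes A$ is generated by global sections at $x$. This applies in particular to $A=L^{\otimes l}$, with $L$ ample and $l\ge r+3n^2\sqrt r$.
\end{introthm}

The two theorems match. If $n\to\infty$ and $5\le p=o(n)$, the examples of Theorem \ref{A} fail to be generated for $l=(1-o(1))\rho$, while Theorem \ref{B} gives generation for $l\ge(1+o(1))\rho$. In terms of the dimension alone we obtain the following.

\begin{introcor}\label{C}
There is a least integer $l(n)$ such that $f_*\omega_Y\otimes L^{\otimes l}$ is globally generated for all $l\ge l(n)$, all ample $L$, and all surjective morphisms $f:Y\to X$ of smooth projective varieties with $\dim X=n$ which are smooth outside a normal crossing divisor. For $n\ge4$,
\[\binom{n-1}{\lfloor n/2\rfloor}-\lfloor n/2\rfloor<l(n)\le\big\lceil n!+3n^2\sqrt{n!}\,\big\rceil.\]
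\end{introcor}

\begin{remark}
We do not close the gap between the exponential and the factorial in Corollary \ref{C}, and our results concern only the case $k=1$ of Conjecture \ref{conj}.
\end{remark}

When the discriminant crosses itself, one irreducible curve $V$ can have a branch in each of the $\binom np$ local strata of dimension $p$ at $x$. In Theorem \ref{A} each branch carries a different local generator of $f_*\omega_Y$, and the residue theorem on $V$ ties these generators together. We arrange $L\cdot V=1$ by blowing up, an idea that goes back to Miranda's examples of small Seshadri constants \cite[Example 5.2.1]{Laz}.

The proof of Theorem \ref{B} follows Kawamata in turning the weights into local boundary divisors. It then cuts down log canonical centres in the manner of Angehrn--Siu \cite{AS} and Helmke \cite{Hel}. The new point is that ties between different local branches cannot be broken, so we bound their number and cut all of them at once.

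\subsection{Technical background}

For $f:Y\to X$ as in Theorem \ref{B} and an effective $\Q$-divisor $D$ on $X$, we write
\[\FF=f_*\omega_Y,\qquad \FF_D=f_*\big(\omega_Y\otimes\JJ(f^*D)\big)\subseteq\FF,\]
where $\JJ$ denotes the multiplier ideal. The first two lemmas are known in substance; compare the parabolic structure used in \cite{Kaw}.

\begin{lemma}\label{local}
Let $f$ be smooth over the complement of $B=B_1+\dots+B_s$, $B_i=\{z_i=0\}$, in a polydisc centred at $x$. Near $x$ there are an analytic frame $(e_a)$ of $\FF$ and $\Q$-divisors $\Delta_a=\sum_i\beta_{a,i}B_i$, with $0\le\beta_{a,i}<1$, such that for every effective $\Q$-divisor $D$,
\[\FF_D=\bigoplus_a\JJ(D+\Delta_a)\,e_a.\]
\end{lemma}

\begin{proof}
Off $B$, the bundle $\mathcal H=f_*\omega_{Y/X}$ is the smallest piece of the Hodge filtration on the primitive middle cohomology of the fibres. Its Hodge metric is given by integration along the fibres. Choose $q$ so that the monodromy becomes unipotent after the base change $z_i=w_i^q$ ($i\le s$). We use two standard facts about unipotent variations. The pullback of $\mathcal H$ extends to a subbundle of Deligne's canonical extension \cite{Sch}. In a frame of the canonical extension, the Hodge metric and its inverse are bounded by a power of $-\log|w_1\cdots w_s|$ \cite{CKS}.

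The Galois group $\mu_q^s$ acts on the extended subbundle, which therefore has a frame of eigenvectors $\wt e_a$ near the origin. There is a unique $\gamma_a\in\{0,\dots,q-1\}^s$ such that $w^{-\gamma_a}\wt e_a$ is invariant. Put $\beta_a=\gamma_a/q$; these are the weights of Notation \ref{not}. The sections
\[e_a=dz_1\wedge\dots\wedge dz_n\otimes w^{-\gamma_a}\wt e_a\]
form a frame of $\FF$ off $B$. Up to logarithmic factors, the squared norm of $\sigma=\sum g_ae_a$ is $\sum_a|g_a|^2\prod_i|z_i|^{-2\beta_{a,i}}$.

Let $|\delta|$ be the absolute value of a multivalued local equation of $D$. We regard $\sigma$ as a holomorphic top form on the complement of $f^{-1}(B)$. Recall that $f$ is proper, that square integrable top forms extend, and that $\JJ(f^*D)=\JJ(f^*(D+\epsilon B))$ for small $\epsilon>0$. By Fubini's theorem, $\sigma$ thus extends to a section of $\FF_D$ if and only if
\[|\sigma|^2\,|\delta|^{-2}\,|z_1\cdots z_s|^{-2\epsilon}\]
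is locally integrable for some $\epsilon>0$. This condition is insensitive to logarithmic factors, so it holds if and only if $g_a\in\JJ(D+\Delta_a)$ for all $a$. The case $D=0$ shows that the $e_a$ form a frame of $\FF$.
\end{proof}

\begin{lemma}\label{van}
If $A$ is a line bundle and $A-D$ is ample, then $H^1(X,\FF_D\otimes A)=0$.
\end{lemma}

\begin{proof}
Let $g:Y'\to X$ be the composition of $f$ with a log resolution of $f^*D$. Then $\FF_D\otimes A=g_*\OO(K_{Y'}+M)$, where
\[M=g^*A-\lfloor g^*D\rfloor\equiv g^*(A-D)+\{g^*D\}.\]
Koll\'ar's vanishing theorem \cite[Corollary 10.15]{Kol} says that $g_*\OO(K_{Y'}+M)$ has no higher cohomology when $M$ is numerically the sum of the pullback of a nef and big $\Q$-divisor and a simple normal crossing divisor with coefficients in $[0,1)$.
\end{proof}

Let $\Gamma$ be an effective $\Q$-divisor on a smooth $n$-fold $U$. By an \emph{lc place at $x$} we mean a divisor over $U$ of log discrepancy $0$ whose centre contains $x$. We need the following facts.
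\begin{enumerate}
\item[(a)] On a log resolution, the union of the divisors of log discrepancy $\le0$ meets each fibre in a connected set \cite[Theorem 5.48]{KM}.
\item[(b)] Let $(U,\Gamma)$ be lc at $x$, with minimal lc centre $Z$ through $x$ of dimension $d\ge1$. Then the log canonical threshold of $\mm_x$ with respect to $(U,\Gamma)$ is at most $d$, and $\mult_xZ\le\binom{n-1}{d-1}$. See \cite{Hel}, in particular Theorem 4.3 there; both bounds are recalled in \cite[\S1]{Han}.
\end{enumerate}

\begin{lemma}\label{cut}
Suppose that $(U,\Gamma)$ is lc at $x$ and has exactly one lc place $F$ at $x$, with centre $Z$ of dimension $d\ge1$. Let $g\in\OO_{U,x}$ restrict to a nonzero element of $\mm_x^{kb}\OO_{Z,x}$, where $k$ and $kb$ are positive integers and $b>d$. Then $(U,\Gamma+\frac1k\operatorname{div}g)$ is not lc at $x$.
\end{lemma}

\begin{proof}
Let $b_0\le d$ be the threshold of $\mm_x$, and take a log resolution of $\Gamma$, $\mm_x$ and $g$ on which $F$ appears. The lc places at $x$ of $(U,\Gamma+\mm_x^{b_0})$ on this model are $F$ and a nonempty set of divisors with centre $x$. Applying (a), with $\mm_x^{b_0}$ replaced by a general $\Q$-divisor, we find that one of the latter, say $F'$, meets $F$. We have $\ord_Fg=0$, and the divisor of $g$ has simple normal crossings with $F+F'$. So, along a component of $F\cap F'$,
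\[\ord_{F'}g=\ord_{F\cap F'}(g|_F)\ge kb\,\ord_{F'}\mm_x.\]
The log discrepancy of $F'$ for $(U,\Gamma)$ is $b_0\ord_{F'}\mm_x$, which is smaller than $\frac1k\ord_{F'}g$.
\end{proof}

\subsection{Proof of the main theorems}

We first construct the examples.

\begin{proof}[Proof of Theorem \ref{A}]
Let $G=\mathfrak S_n$, let $S_0=\{1,\dots,p\}$, and let $G_0\subset G$ be the stabiliser of $S_0$.

\step{Step 1: A twisted product.} Choose a smooth projective curve $C_0$ of genus at least $2$ with a nonconstant map $\varphi$ to an elliptic curve $E$. After a translation, $\varphi$ is \'etale over the $p$-torsion points. As $G$ is generated by two elements, there is a connected \'etale Galois cover $C\to C_0$ with group $G$. From now on $\varphi$ denotes the composition $C\to E$. Put
\[\wt X_0=\{(c,y_1,\dots,y_n)\in C\times E^n\ :\ y_1+\dots+y_n=p\,\varphi(c)\}\simeq C\times E^{n-1}.\]
The group $G$ acts freely on $\wt X_0$, through its action on $C$ and by permuting the $y_i$. The divisors $B_i=\{y_i=0\}$ have simple normal crossings. Indeed, any $n-1$ of them meet transversally in every fibre over $C$, and the intersection of all $n$ is the reduced scheme $\{p\varphi=0\}$.

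For each $p$-element subset $S\subset\{1,\dots,n\}$, let $V_S$ be the section of $\wt X_0\to C$ defined by
\[y_i=\varphi(c)\quad(i\in S),\qquad y_i=0\quad(i\notin S).\]
These curves are permuted transitively by $G$. Fix $\wt x=(c_0,0,\dots,0)$ with $\varphi(c_0)=0$. Every $V_S$ contains the whole orbit of $\wt x$.

\step{Step 2: Blowing up.} Fix an integer $m>(\deg\varphi)^2$. Choose points $\gamma_0,\dots,\gamma_{m+1}\in C$ with distinct images in $C_0$, such that no $\varphi(\gamma_j)$ is killed by $p(p-1)$. Consider the codimension two subvarieties
\[T_0=\{c=\gamma_0,\ y_1=\varphi(\gamma_0)\},\qquad T_j=\{c=\gamma_j,\ y_1=0\}\quad(1\le j\le m),\]
and the point $o\in V_{S_0}$ over $\gamma_{m+1}$. Their $G$-translates lie in distinct fibres over $C$. Let $\wt X_1\to\wt X_0$ be the blow-up of all the $gT_j$. Let $\wt X\to\wt X_1$ be the blow-up of the orbit of $o$, with exceptional divisor $\Theta$.

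We keep the names $B_i$ and $V_S$ for the strict transforms. By the choice of the $\gamma_j$, each centre has normal crossings with $\sum B_i$, so $\sum B_i$ still has simple normal crossings. Define
\[X=\wt X/G,\qquad X'=\wt X/G_0.\]
These are smooth projective $n$-folds, and $\pi:X'\to X$ is \'etale of degree $\binom np$. Let $x\in X$ be the image of $\wt x$. The curve $V'=V_{S_0}/G_0$ is a section of $X'\to C/G_0$. It contains $\pi^{-1}(x)$, and $\pi$ maps it birationally onto a curve $V\subset X$.

Let $\Delta'\subset X'$ be the reduced image of $\sum_{i\notin S_0}B_i$. We claim that
\begin{equation}\label{deg}
(K_{X'}+\Delta')\cdot V'=\deg K_{V'}+\binom{n-1}{p-1}+p-1.
\end{equation}
On $\wt X_0$ the divisor $K+\sum_{i\notin S_0}B_i$ has degree $\deg K_C$ on $V_{S_0}$. Since $V_{S_0}$ is a section, it has intersection number $1$ with the exceptional divisor of each centre that it meets. These centres are:
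\begin{itemize}
\item the $gT_j$ with $j\ge1$ and $g(1)\notin S_0$, which have discrepancy $0$;
\item the $p\,(n-1)!$ subvarieties $gT_0$ with $g(1)\in S_0$, which have discrepancy $1$;
\item the points $go$ with $g\in G_0$, which have discrepancy $(n-1)-(n-p)=p-1$.
\end{itemize}
Summing and dividing by $|G_0|=p!\,(n-p)!$ gives \eqref{deg}.

\step{Step 3: An ample line bundle of degree one on $V$.} Let $\Sigma$ be the blow-up of $C\times E$ at the points $(h\gamma_0,\varphi(\gamma_0))$ and $(h\gamma_j,0)$, where $1\le j\le m$ and $h\in G$ fixes $1$. The map $(c,y)\mapsto(c,y_1)$ lifts to a morphism $\psi:\wt X\to\Sigma$. Put $\psi_g=\psi\circ g^{-1}$.

The strict transforms $Z,Z'\subset\Sigma$ of the zero section and of the graph of $\varphi$ satisfy
\[Z^2=-m\,(n-1)!,\qquad Z'^2=-(n-1)!,\qquad Z\cdot Z'=\deg\varphi.\]
This matrix is negative definite. Hence there are an ample divisor $A_\Sigma$ and positive integers $a,a'$ such that $P=A_\Sigma+aZ+a'Z'$ has degree $0$ on $Z$ and on $Z'$. On any other curve, the degree of $P$ is at least that of $A_\Sigma$. Put
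\[\wt P=\sum_{g\in G}\psi_g^*P,\qquad\wt A=\sum_{g\in G}\psi_g^*A_\Sigma.\]
Note that $\wt P\cdot V_S=0$. We claim that there is a constant $\kappa$ such that
\begin{equation}\label{comp}
\wt A\cdot\Gamma\le\kappa\,\wt P\cdot\Gamma
\end{equation}
for every irreducible curve $\Gamma\subset\wt X$ other than the $V_S$.

Call $g$ \emph{bad} if $\psi_g(\Gamma)$ is $Z$ or $Z'$. If every $g$ were bad, then $\Gamma$ would dominate $C$ and each $y_i$ would be equal to $0$ or to $\varphi$ on $\Gamma$. The equation of $\wt X_0$ would then force $\Gamma$ to be some $V_S$. So some $g_0$ is not bad. If $g$ is not bad, then $\psi_g^*A_\Sigma\cdot\Gamma\le\psi_g^*P\cdot\Gamma$. If $g$ is bad, then $\psi_g^*A_\Sigma\cdot\Gamma$ is at most a constant times $\deg(\Gamma\to C)$, and hence at most a constant times $\psi_{g_0}^*A_\Sigma\cdot\Gamma$. Since $P$ is nef, \eqref{comp} follows.

The $\psi_g$ together induce a finite morphism $\wt X_1\to\Sigma^{G}$, so $\wt A$ is the pullback of an ample divisor on $\wt X_1$. Thus $\kappa'\wt A-\Theta$ is ample for large $\kappa'$. By \eqref{comp}, for a large integer $\kappa''$ the divisor $\kappa''\wt P-\Theta$ is nonnegative on every curve other than the $V_S$. On $V_{S_0}$ it has degree $-|G_0|$. Being $G$-invariant, it is the pullback of a divisor $Q$ on $X$, which has degree $-1$ on $V$ and is nonnegative on every other curve.

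Choose any ample divisor $A$ on $X$, put $\alpha=A\cdot V$, and define
\[L=A+(\alpha-1)Q.\]
Then $L\cdot V=1$ and $L-\frac1\alpha A$ is nef. So $L$ is ample, and $\pi^*L\cdot V'=1$.

\step{Step 4: A residue relation.} Regard $\pi^{-1}(x)$ as a reduced divisor $\Xi$ on $V'$, of degree $\binom np$. Choose an effective divisor $R$ on $V'$, disjoint from $\Xi$, of degree $\binom{n-1}p-p-l$. By \eqref{deg},
\[\big(K_{X'}+\Delta'+(l+1)\pi^*L\big)\cdot V'=\deg(K_{V'}+\Xi-R).\]
As $V'$ is a section of $X'\to C/G_0$, every line bundle of degree zero on $V'$ extends to a numerically trivial one on $X'$. We can therefore choose $\tau\equiv0$ such that $M=\Delta'+\pi^*L+\tau$ satisfies
\[(K_{X'}+M+l\pi^*L)|_{V'}\sim K_{V'}+\Xi-R.\]
By the residue theorem, the values along $\Xi$ of the sections of this line bundle satisfy a nontrivial linear relation. Hence $\pi_*\OO(K_{X'}+M)\otimes L^{\otimes l}$ is not generated by global sections at $x$.

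\step{Step 5: The morphism.} For large $q$, the divisor
\[qM-(q-1)\Delta'=\Delta'+q(\pi^*L+\tau)\]
is very ample, and its sections separate the points of every fibre of $\pi$. Let $H$ be a general member of its linear system; in particular $H\cap\Xi=\emptyset$. The pullback of $H$ to $\wt X$ has $\binom np$ translates, indexed by $G/G_0$. They are cut out by the components of a general member of a space of sections generating a direct sum of $\binom np$ line bundles. By Bertini's theorem, these translates and the $B_i$ form a simple normal crossing divisor. Its image $B\subset X$ thus has normal crossings.

Let $Y$ be a resolution of the cyclic cover of degree $q$ of $X'$ defined by $qM\sim(q-1)\Delta'+H$, chosen to be an isomorphism over the complement of $\Delta'+H$. It is irreducible because $H$ is reduced. The composition $f:Y\to X$ is \'etale outside $B$. By the theory of cyclic covers \cite[\S3]{EV}, which applies \'etale locally, the direct image of $\omega_Y$ on $X'$ is
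\[\bigoplus_{i=0}^{q-1}\OO\Big(K_{X'}+iM-\big\lfloor\tfrac iq\big((q-1)\Delta'+H\big)\big\rfloor\Big).\]
The term $i=1$ is $\OO(K_{X'}+M)$. By Step 4, $f_*\omega_Y\otimes L^{\otimes l}$ is not generated at $x$.

Finally we compute the width. The points of $\Xi$ correspond to the $p$-element subsets $S$. On the $q$ sheets over the point labelled by $S$, the loops around the branches $B_i$ with $i\notin S$ all act by the same $q$-cycle, and the other loops act trivially. So the weights at $x$ are the vectors $\frac jq\mathbf 1_{S^c}$ with $0\le j<q$. These form $\binom np$ chains, and nonzero members of different chains are incomparable. Hence $\rho(f,x)=\binom np$.
\end{proof}

We turn to Theorem \ref{B}. Let $B$ be a reduced divisor on a smooth projective $n$-fold $X$, with normal crossings at $x$. Fix an \'etale neighbourhood $(U,x)\to(X,x)$ on which $B$ becomes a simple normal crossing divisor $B_1+\dots+B_s$, with every $B_i$ passing through $x$. We use the same letter for a divisor on $X$ and for its pullback to $U$.

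\begin{proposition}\label{isolate}
Let $(\Delta_a)_{a\in I}$ be a nonempty finite family of $\Q$-divisors $\sum_i\beta_{a,i}B_i$, with $0\le\beta_{a,i}<1$. Assume that at most $\rho$ of them are pairwise incomparable, and put
\[r=\min\{\rho,n!\},\qquad N_d=d\,\Big(r\binom{n-1}{d-1}\Big)^{1/d},\qquad N=N_1+\dots+N_n.\]
Let $L$ be an ample $\Q$-divisor on $X$ with $L^{\dim V}\cdot V\ge1$ for every subvariety $V\ni x$, and let $t>N$. Then there is an effective $D\sim_\Q t'L$, with $t'<t$, such that none of the pairs $(U,D+\Delta_a)$ is klt at $x$, and at least one of them is klt on a punctured neighbourhood of $x$.
\end{proposition}

\begin{proof}
For an effective $\Q$-divisor $D$ on $X$, let $I(D)$ be the set of $a\in I$ such that $(U,D+\Delta_a)$ is lc at $x$. We call $D$ \emph{critical} if $I(D)\ne\emptyset$ and none of the pairs is klt at $x$. The \emph{dimension} of a critical $D$ is the largest dimension at $x$ of the non-klt locus of $(U,D+\Delta_a)$ for $a\in I(D)$. We need a critical divisor of dimension $0$.

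For any rational $u>n$ there is an effective $\Q$-divisor in the class $uL$ with multiplicity greater than $n$ at $x$. The pairs $(U,\Delta_a)$ are klt, so some multiple of this divisor, with coefficient less than $1$, is critical. It has dimension at most $n-1$, and $n\le N_n$. It now suffices to show how to lower the dimension.

\step{Step 1: Breaking global ties.} Let $D$ be critical. Take a projective log resolution $\mu:X'\to X$ of $B+D$. Let $\sum E_j$ be the simple normal crossing divisor formed by the exceptional divisors and the strict transforms, and write $\mu^*D=\sum d_jE_j$. By a \emph{branch} of $E_j$ we mean an irreducible component of $E_j\times_XU$ whose image contains $x$. Distinct branches of the same $E_j$ are disjoint, because $E_j$ is smooth. For a branch $F$, let $\lambda_a(F)>0$ be its log discrepancy for $(U,\Delta_a)$.

For rational $g_j>0$ in a suitable bounded open set, $\mu^*L-\sum g_jE_j$ is ample. Let $H$ be a general effective $\Q$-divisor with small coefficients in this class. Then $H+\sum g_jE_j=\mu^*D_1$ for an effective $D_1\sim_\Q L$. For small rational $\epsilon>0$, the divisor $D'=c\,(D+\epsilon D_1)$ is critical, where
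\[c=\max_{a\in I}\ \min_{j}\ \min_{F\text{ a branch of }E_j}\ \frac{\lambda_a(F)}{d_j+\epsilon g_j}\ \le\ 1.\]
For $\epsilon$ small enough, $I(D')\subseteq I(D)$, and for $a\in I(D')$ each branch attaining the minimum is an lc place of $(U,D+\Delta_a)$. So the dimension has not increased. Having fixed $\epsilon$, choose the $g_j$ general, so that fractions belonging to different $j$ are different.

We replace $D$ by $D'$, at the cost of an arbitrarily small multiple of $L$. There is now a single divisor $E=E_j$ such that, for every $a\in I(D)$, the lc places of $(U,D+\Delta_a)$ at $x$ on $X'\times_XU$ are branches of $E$. By the connectedness property (a) there is exactly one such branch, which we call $F_a$. It is then the only lc place at $x$ on any model. Its image $Z_a$ is the minimal lc centre at $x$, and is a component of $Z\times_XU$, where $Z=\mu(E)$. Put $d=\dim Z$. If $d=0$ we are done, so assume $d\ge1$.

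\step{Step 2: At most $r$ of the $F_a$ are distinct.} Let $a,a'\in I(D)$. If $\Delta_a\le\Delta_{a'}$, then $F_a$ is also an lc place of $(U,D+\Delta_{a'})$, and so $F_a=F_{a'}$. Thus there are at most $\rho$ distinct $F_a$.

For a branch $F$ of $E$, put $w(F)=(\ord_FB_1,\dots,\ord_FB_s)$. The log discrepancy of $F$ for $(U,D+\Delta_a)$ is
\[1+\ord_EK_{X'/X}-\ord_ED-\sum_i\beta_{a,i}\,w(F)_i.\]
It depends on $F$ only through $w(F)$. Hence $w(F_a)=w(F_{a'})$ implies $F_a=F_{a'}$.

On the other hand, any two branches $F,F'$ map onto dense open subsets of $E$. Choose general points of $F$ and $F'$ with the same image $y\in E$. At both points, the morphism $X'\times_XU\to U$ together with the divisor $B$ is analytically isomorphic to $\mu$ at $y$. So the nonzero entries of $w(F)$, and also those of $w(F')$, are the orders along $E$ of the analytic components of $B$ at $\mu(y)$. Thus $w(F')$ is a permutation of $w(F)$, and there are at most $s!\le n!$ distinct $F_a$.

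\step{Step 3: Cutting all the branches.} By Step 2 and (b), the multiplicities at $x$ of the distinct $Z_a$ add up to at most $r\binom{n-1}{d-1}$. Let $u>N_d$ be rational, and choose a rational $b>d$ with $u^d>b^d\,r\binom{n-1}{d-1}$. Compare the Hilbert polynomial of $L$ on $Z$ with the Hilbert--Samuel polynomials of the $Z_a$ at $x$. For $k$ large and divisible, we find a nonzero section of $kuL|_Z$ whose germ lies in $\mm_x^{kb}\OO_{Z_a,x}$ for every $a\in I(D)$. It is nonzero on each $Z_a$, since $Z_a$ dominates $Z$.

For large $k$ this section extends to $X$, and $\mathcal I_Z\otimes\OO(kuL)$ is globally generated. Let $kD_2$ be the divisor of a general extension, so that $D_2\sim_\Q uL$. By Lemma \ref{cut}, $(U,D+D_2+\Delta_a)$ is not lc at $x$ for any $a\in I(D)$. For small rational $\epsilon>0$ we therefore have, at $x$:
\begin{itemize}
\item if $a\notin I(D)$, then $(U,(1-\epsilon)D+\Delta_a)$ is not lc;
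\item if $a\in I(D)$, then $(U,(1-\epsilon)D+\Delta_a)$ is klt, and $(U,(1-\epsilon)D+D_2+\Delta_a)$ is not lc.
\end{itemize}
So $D''=(1-\epsilon)D+cD_2$ is critical for some $0<c<1$, and $I(D'')\subseteq I(D)$. For $a\in I(D'')$, the non-klt locus of $(U,D''+\Delta_a)$ near $x$ lies in $\Supp D_2$. By Bertini's theorem it also lies over $Z$. Since $Z\not\subset\Supp D_2$, the dimension of $D''$ is less than $d$.

We now repeat Steps 1--3. Each $d\in\{1,\dots,n-1\}$ occurs at most once, and increases the coefficient of $L$ by at most $N_d$ plus an arbitrarily small amount. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We may assume that $\FF\ne0$, so that $r\ge1$. For $d\ge2$ we have $N_d\le d\binom nd^{1/d}\sqrt r\le3n\sqrt r$, and $N_1=r$. Thus $N<r+3n^2\sqrt r$. Choose a rational number $t$ between the two, and put $L=\frac1tA$.

Trivialise $A$ near $x$, and let $\ell$ be a nonzero linear form on the fibre of $\FF$ at $x$. By Nakayama's lemma, it suffices to find a global section of $\FF\otimes A$ on which $\ell$ does not vanish. Take the frame $(e_a)$ of Lemma \ref{local}, and apply Proposition \ref{isolate} to the $\Delta_a$ with $a\in I=\{a:\ell(e_a)\ne0\}$. We obtain a divisor $D$ with $A-D$ ample.

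For every $a\in I$ we have $\JJ(D+\Delta_a)\subseteq\mm_x$. By Lemma \ref{local}, $\ell$ vanishes on the stalk of $\FF_D$. For some $a_0\in I$, the ideal $\JJ(D+\Delta_{a_0})$ contains a power of $\mm_x$ near $x$. The class of $e_{a_0}$ therefore defines a global section of $(\FF/\FF_D)\otimes A$, supported at $x$. By Lemma \ref{van} it lifts to $\sigma\in H^0(X,\FF\otimes A)$, and $\ell(\sigma)=\ell(e_{a_0})\ne0$.
\end{proof}

Corollary \ref{C} follows from Theorem \ref{B} and from Theorem \ref{A} with $p=\lfloor n/2\rfloor$.

\begin{remark}
If $B$ has simple normal crossings in a Zariski neighbourhood of $x$, we may take $U$ open in $X$. Then $E$ has only one branch, and the proof works with $r=1$, whatever the width. This is the only place where the two notions of normal crossing differ, and it explains why Kawamata's bound is quadratic.
\end{remark}

\subsection{Examples with connected fibres}

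The failure in Theorem \ref{A} is not peculiar to generically finite morphisms.

\begin{proposition}\label{fibre}
Let $X$, $L$, $x$ and $l$ be as in Theorem \ref{A}. There is a smooth projective variety $Y_2$ of dimension $n+1$ with a surjective morphism $f_2:Y_2\to X$, which has connected fibres and is smooth outside a normal crossing divisor, such that $f_{2*}\omega_{Y_2}\otimes L^{\otimes l}$ is not generated at $x$.
\end{proposition}

\begin{proof}
Let $f:Y\to X$ and $B$ be as constructed above. Let $f_1:Y_1\to X$ be an equivariant resolution of the Galois closure of $f$, \'etale outside $B$, with group $G_1$. The trace map shows that $f_*\omega_Y$ is a direct summand of $f_{1*}\omega_{Y_1}$.

Choose a connected smooth projective curve $F$ on which $G_1$ acts freely, with quotient of genus at least $2$, and put $Y_2=(Y_1\times F)/G_1$. Then $Y_2$ is smooth, and $f_2:Y_2\to X$ is an \'etale locally trivial bundle with fibre $F$ outside $B$. Moreover
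\[f_{2*}\omega_{Y_2}=\big(f_{1*}\omega_{Y_1}\otimes H^0(F,\omega_F)\big)^{G_1}.\]
By the Chevalley--Weil formula, $H^0(F,\omega_F)$ contains the regular representation of $G_1$. So $f_{1*}\omega_{Y_1}$, and with it $f_*\omega_Y$, is a direct summand of $f_{2*}\omega_{Y_2}$.
\end{proof}

\end{document}
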